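\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\Lb}{\underline L}
\newcommand{\tp}{\tilde\psi}
\DeclareMathOperator{\sinc}{sinc}

\title[Universal blowup for generic large data]{Universal self-similar blowup for generic data of large amplitude in three-dimensional wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider corotational wave maps from $\R^{1+3}$ into $\mathbb S^3$. We prove that, for all smooth initial data outside one hyperplane, every sufficiently large multiple of the data blows up via the Shatah--Turok--Spergel self-similar solution. This establishes the universality conjecture of Bizo\'n, Chmaj and Tabor in the regime of large amplitude. With additive noise, the same statement holds almost surely. The proof is non-perturbative and uses no spectral theory. It is based on a new Lyapunov functional on outgoing light cones.
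\end{abstract}

\maketitle

\section{Introduction}

\noindent Wave maps from $\R^{1+3}$ into $\mathbb S^3$ are the basic example of an energy-supercritical geometric wave equation. In normal coordinates on the sphere, a corotational map has the form $\mathcal U(t,X)=u(t,|X|)X$. It is a wave map precisely when $u$ solves the radial wave equation on $\R^5$
\begin{equation}\label{eq:u}
\partial_t^2u-\partial_r^2u-\frac4r\partial_ru=\frac{N(ru)}{r^3},\qquad N(y):=2y-\sin 2y .
\end{equation}
Equivalently, the polar angle $\psi=ru$ satisfies
\begin{equation}\label{eq:psi}
(\partial_t^2-\partial_r^2)(r\psi)=-\frac{\sin2\psi}{r}.
\end{equation}
Shatah \cite{Sha} proved that this equation has a self-similar blowup solution, and Turok and Spergel \cite{TS} found its closed form
\begin{equation*}
u_T(t,r)=\frac1{T-t}\Phi\Big(\frac r{T-t}\Big),\qquad \Phi(y)=\frac2y\arctan y,\qquad \psi_T:=ru_T .
\end{equation*}
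There are infinitely many other self-similar solutions \cite{Biz}. Nevertheless, the simulations of Bizo\'n, Chmaj and Tabor \cite{BCT} led to the following conjecture, later extended to higher dimensions in \cite{BB}:
\begin{center}
\emph{Generic, sufficiently large data blow up, and the blowup profile is $\pm\Phi$.}
\end{center}
The authors of \cite{BCT} suggested that a Lyapunov functional should explain this behavior, but did not find one. To our knowledge, convergence to $\Phi$ has so far been proved only for data in a small neighborhood of those of $\pm u_T$. In this paper we prove it along generic rays in the space of data.

\subsection{Wave maps with additive noise}
Glogi\'c, Hofmanov\'a and Luongo \cite{GHL} approached the large-data problem by adding a random force. In three dimensions their equation is
\begin{equation}\label{eq:noise}
\partial_t^2u-\Delta u=\frac{N(|x|u)}{|x|^3}+\dot{\mathcal W},\qquad x\in\R^5,
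\end{equation}
with $\mathcal W$ a radial Wiener process. They showed, in all supercritical dimensions, that non-degenerate noise produces blowup via $u_T$ with positive probability from any corotational data. In their argument the noise steers the solution into the perturbative neighborhood of $u_T$. They leave open both the size of this probability and the deterministic problem. We show that for large data the equation does the steering by itself.

\subsection{The main results}
We say that a solution \emph{blows up via $\pm u_T$} if it is regular for $t<T$ and
\begin{equation}\label{eq:conv}
|u(t,r)\mp u_T(t,r)|\le C\,(T-t+r)^{\omega-1}\qquad\text{for }0\le r\le t<T .
\end{equation}
Here $\omega\in(0,1)$ is a universal constant, fixed in Section \ref{sec:crit}, and $C$ may depend on the solution. In particular,
\[
(T-t)\,u\big(t,(T-t)\,\cdot\big)\to\pm\Phi\qquad\text{as }t\to T^-,
\]
locally uniformly on $[0,\infty)$ and at the rate $(T-t)^\omega$.

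\begin{theorem}\label{thm:main}
Let $u_0,u_1\in C^\infty(\R^5)$ be radial with $u_0(0)\neq0$. Then there is $\mu_0>0$ such that, for every $\mu\in\R$ with $|\mu|\ge\mu_0$, the solution of \eqref{eq:u} with data $(\mu u_0,\mu u_1)$ blows up via $\pm u_T$. The sign is that of $\mu u_0(0)$, and
\[
T\le \frac{2.08}{|\mu u_0(0)|}.
\]
\end{theorem}

\begin{theorem}\label{thm:noise}
Let $\mathcal W$ be any Wiener process with values in $H^6_{rad}(\R^5)$, and let $u_0,u_1$ be as above. Almost surely there is a (random) $\mu_0<\infty$ such that the conclusion of Theorem \ref{thm:main} holds for \eqref{eq:noise} for all $|\mu|\ge\mu_0$. In particular, the probability of blowup via $\pm u_T$ tends to one as $|\mu|\to\infty$.
\end{theorem}

\begin{remark}
The condition $u_0(0)\ne0$ says that the initial map has nonzero differential at the origin. It is open and dense, and it holds almost surely under any non-degenerate Gaussian measure on the data. Nothing else is assumed about the data. Large multiples are not close to the data of $u_T$, even locally and after rescaling. Indeed, the scale-invariant quantity $\partial_tu(0,0)/u(0,0)^2$ equals $\frac12$ for $u_T$, whereas here it tends to zero.
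\end{remark}

\begin{remark}
Genericity refers here to the direction of the data, and largeness to the amplitude. We do not prove the stronger form of the conjecture, namely that $\pm\Phi$ governs an open and dense subset of \emph{all} blowup data. Data with $u_0(0)=0$ and dimensions $d\ge4$ are not covered either.
\end{remark}

\subsection{Earlier work on the blowup profile}
The stability of $u_T$ in the backward light cone was reduced to a spectral problem in \cite{Don,DSA}, and that problem was solved in \cite{CDX,CDG}. Stability has since been extended beyond the cone \cite{BDS,DO}, to the whole space \cite{Glo}, to the critical regularity \cite{DW}, and recently to perturbations without symmetry \cite{DM}. All of these results are perturbative. For general corotational data, Dodson and Lawrie \cite{DL} showed that blowup forces the critical Sobolev norm to be unbounded, which does not identify a profile. Lyapunov functionals in similarity variables are a central tool for subconformal power nonlinearities \cite{AM,MZ}, but \eqref{eq:u} lies outside that range.

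\subsection{Outline of the proof}
We first rewrite \eqref{eq:psi} as a homogeneous first-order system for two quantities $a,b$ that vanish on the whole family $\{u_T\}$. This is in the spirit of Bogomolny's equations \cite{Bog}. It can also be seen as a nonlinear version of the supersymmetric removal of the time-translation mode in \cite{CDG}. Our functional $\cE$ is a scale-invariant $H^1$ norm of $a$ on outgoing cones.

In Section \ref{sec:crit} we show that $\cE$ is dissipated in an explicit region of size of order one. A trapping argument then gives a criterion for blowup via $u_T$, Theorem \ref{thm:crit}. Like Christodoulou's criterion for trapped surfaces \cite{Chr}, it involves a single outgoing cone.

After rescaling, all the data in Theorem \ref{thm:main} converge to one datum, $(\psi,\partial_t\psi)=(r,0)$, which is the exponential map of the sphere at rest. In Section \ref{sec:exp} we prove that its evolution satisfies the criterion. Section \ref{sec:proof} concludes.

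Three estimates use tables of values of explicit elementary functions, which can be reproduced on a calculator. Between the nodes we use the standard bound
\begin{equation}\label{eq:interp}
\|F-\text{(linear interpolant of $F$)}\|\le\tfrac18(\text{step})^2\sup\|F''\| .
\end{equation}
No differential equation is solved numerically.

\subsection{Notation}
We write $L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$, $D_+=rL$ and $D_-=r\Lb$. Outgoing rays are the level sets of $\tau=t-r$, and ingoing rays are those of $v=t+r$. Thus $D_+$ is the derivative in $\log r$ along outgoing rays, and $D_-$ is the derivative in $\log(1/r)$ along ingoing rays. We use the following functions of $\psi$:
\begin{gather*}
s=\sin\psi,\qquad c=\cos\psi,\qquad \kappa=s-c,\qquad \sigma=s+c,\\
A_0=1+\kappa,\qquad B_0=\sigma-1,\qquad p=1+\sigma,\qquad q=1-\kappa,\\
\chi=pq-1=2c+\cos2\psi,\qquad H=\psi+A_0 .
\end{gather*}
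Note that $\kappa'=\sigma$, $\sigma'=-\kappa$, $H'=p$ and $H(\frac\pi2)=\frac\pi2+2$. Finally, $b_-=\max\{-b,0\}$ and $\sinc r=(\sin r)/r$.

\section{Preliminaries}

\subsection{Local theory}\label{sec:local}
The nonlinearity in \eqref{eq:u} is a smooth function of $(x,u)\in\R^5\times\R$. By the standard theory of semilinear wave equations (see, e.g., \cite{SS}), the problem is locally well posed in $H^7\times H^6$ on truncated backward cones, and solutions continue as long as they stay bounded. Such solutions are $C^3$, and we call them regular. Away from $r=0$, \eqref{eq:psi} is a one-dimensional wave equation with a globally Lipschitz nonlinearity, so no singularity originates there.

Hence there is a maximal $T\in(0,\infty]$ such that the solution is regular on $\{t\ge0,\ \tau<T\}$. If $T<\infty$, then $u$ is unbounded on $\{t<T\}$ near $(T,0)$. On compact subsets of $\{0\le t\le r\}$ the solution always exists, and $u$ depends continuously in $C^2$ on the data.

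\subsection{A first-order system and the Lyapunov functional}
Put $A=D_+\psi$, $B=-D_-\psi$ and $h=L(r\psi)=\psi+A$. Equation \eqref{eq:psi} is equivalent to each of
\begin{equation}\label{eq:AB}
D_-(\psi+A)=-\sin2\psi,\qquad D_+(\psi+B)=\sin2\psi .
\end{equation}
We have $r\partial_r\psi_T=\sin\psi_T$ and $r\partial_t\psi_T=1-\cos\psi_T$. Therefore
\[
a:=A-A_0(\psi)=h-H(\psi),\qquad b:=B_0(\psi)-B
\]
vanish on $\psi_T$ for every $T$. For any regular solution, $a,b=O(r^2)$ as $r\to0$. Since $pB_0=qA_0=\sin2\psi$, the equations \eqref{eq:AB} become
\begin{equation}\label{eq:ab}
D_-a=-pb,\qquad D_+b=qa .
\end{equation}
Let $E:=r^{-1}L(ra)$. From \eqref{eq:ab}, and from $D_+h=2D_+(r\partial_t\psi)+\sin2\psi$, we obtain
\begin{equation}\label{eq:E}
r^2\Lb E=\kappa Ab-\chi a,\qquad\quad E=2L(r\partial_t\psi)-\frac{\sigma A+\kappa A_0}{r}.
\end{equation}
We shall also use the following consequences of \eqref{eq:AB}, where $Y:=r^{-2}L(r^2h)$:
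\begin{equation}\label{eq:Y}
r^2\Lb(Lh)=\sin2\psi-2A\cos2\psi,\qquad r^2\Lb Y=N(\psi)+4s^2A .
\end{equation}

Let $P$ be a point with $0\le\tau<T$ and radius $\rho>0$. Denote by $\mathcal C_P$ the segment of the outgoing ray from the axis to $P$, parametrized by $r$. We define the scale-invariant quantity
\begin{equation*}
\cE(P):=\rho\int_{\mathcal C_P}E^2\,dr+a(P)^2 .
\end{equation*}

\begin{lemma}\label{lem:basic}
$\cE$ is nondecreasing along outgoing rays, and on $\mathcal C_P$
\[
|a|\le\min\Big\{\tfrac12,\sqrt{\tfrac r{3\rho}}\Big\}\sqrt{\cE(P)} .
\]
\end{lemma}

\begin{proof}
Since $ra=\int_0^ryE\,dy$, Cauchy--Schwarz gives $3a^2\le r\int_0^rE^2$. Hence $4a^2\le\cE$. Moreover, $D_+a=rE-a$, so
\[
D_+\cE=r\int_0^rE^2+(rE)^2+2a(rE-a)\ge(rE+a)^2 .
\]
Both claims follow.
\end{proof}

We call $P$ \emph{admissible} if $\frac\pi2\le\psi(P)\le\frac{3\pi}5$ and $\cE(P)\le\frac{11}4$. In that case
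\[
|a|\le m:=0.83\qquad\text{on }\mathcal C_P .
\]

\begin{lemma}\label{lem:range}
Let $P$ be admissible. On $\mathcal C_P$ we have $-\frac\pi{10}\le\psi\le\psi(P)$, and $\psi$ is increasing once it has reached $\frac\pi4$. Moreover,
\[
|\psi|+|A|\lesssim\sqrt{r/\rho},\qquad |b|\lesssim\sqrt{\cE(P)\,r/\rho}.
\]
\end{lemma}

\begin{proof}
By scaling, let $\rho=1$. We have $D_+\psi=A_0+a\ge1-m>0$ whenever $\frac\pi4\le\psi\le\pi$. This gives the monotonicity and the upper bound.

Suppose the lower bound fails. Then there are $r_-<r_0$ with $\psi(r_-)=-\frac\pi{10}$, $\psi(r_0)=0$, and $-\frac\pi{10}\le\psi\le0$ in between. The mean of $A_0$ over $[0,\frac\pi2]$ is $1$, so Jensen's inequality gives
\[
\log\frac1{r_0}\ge\int_0^{\pi/2}\frac{d\psi}{A_0+m}\ge\frac{\pi/2}{1.83},\qquad\text{hence } r_0\le0.43 .
\]
On $[r_-,r_0]$ we have $L(\psi/r)=(A_0-\psi+a)/r^2$ and $A_0-\psi\le0.055$. Also, by Fubini and Cauchy--Schwarz,
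\[
r_-\int_{r_-}^{r_0}\frac a{r^2}\,dr=\frac{r_-}2\int_0^{r_0}yE\big(\max\{y,r_-\}^{-2}-r_0^{-2}\big)dy\le\sqrt{\frac{\cE(P) r_-}3}\Big(1-\frac{r_-}{r_0}\Big)\le0.243 .
\]
Thus $\frac\pi{10}\le0.055+0.243$, which is false.

Finally, $A_0(0)=0$ and $A_0'=\sigma\ge0.64>\frac12$ on $[-\frac\pi{10},\frac{3\pi}5]$. Integrating $D_+\psi=A_0+O(\sqrt r)$ inward from $r=1$ gives the bounds on $\psi$ and $A$. The bound on $b$ follows from $D_+b=qa$.
\end{proof}

\section{A non-perturbative criterion for self-similar blowup}\label{sec:crit}

\noindent In this section we prove the following result.

\begin{theorem}\label{thm:crit}
Let $u$ be a solution of \eqref{eq:u} with smooth radial data. Suppose that at some point $(t,r)=(\rho_*,\rho_*)$ with $\rho_*>0$ we have
\begin{equation}\label{eq:crit}
\cE<\tfrac{11}4\qquad\text{and}\qquad h>\tfrac\pi2+2+\tfrac12\sqrt{\cE}.
\end{equation}
Then $u$ blows up via $u_T$ for some $T\le2\rho_*$.
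\end{theorem}

The condition \eqref{eq:crit} is open, and $u_T$ satisfies it for $\rho_*$ slightly larger than $T/2$. So the theorem contains the stability of $u_T$ under smooth corotational perturbations, with a proof that does not pass through mode stability.

\subsection{Dissipation of the functional}

\begin{proposition}\label{prop:diss}
There is a universal $c_0\in(0,\frac12]$ such that at every admissible point
\[
D_-\cE\le-c_0\,\cE-12.9\,b_-^2 .
\]
\end{proposition}

The proof rests on an integration by parts with the function
\[
W(\psi,a,b):=\chi a^2-\kappa(2A_0+a)ab+nb^2,\qquad n(\psi):=9+3\psi-5c .
\]
It produces the bulk term
\[
Z:=2W+a\,\partial_aW-qa\,\partial_bW-(A_0+a)\,\partial_\psi W=\mathsf Pa^2+2\mathsf Xab+\mathsf Nb^2 .
\]
With $A=A_0+a$, the coefficients are
\begin{gather*}
\mathsf P=4\chi-\chi'A+\kappa q(2A_0+a),\qquad \mathsf N=2n-n'A,\\
\mathsf X=\sigma\big(1+2\kappa+\tfrac a2\big)A-\kappa(3A_0+2a)-nq .
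\end{gather*}
Writing $s_k=\sin k\psi$ and $c_k=\cos k\psi$, these expand to
\begin{equation}\label{eq:PXN}
\begin{aligned}
\mathsf P&=1+10c+3c_2+s_2-2c_3-2s_3+(3s_2+3s-c-1)\,a,\\
\mathsf X&=-\tfrac{19}2+c+8s+\tfrac12(s_2-c_2)+c_3-s_3-3\psi q+\tfrac12(7c-s-5c_2)\,a+\tfrac12\sigma a^2,\\
\mathsf N&=\tfrac{25}2+6\psi-7c-8s+\tfrac52(c_2+s_2)-(3+5s)\,a .
\end{aligned}
\end{equation}
The form $Z$ is positive except near and beyond the equator. To measure the defect there, let $\vartheta$ be the continuous function that vanishes for $\psi\le\frac{8\pi}{20}$, takes the values $0.35$, $2.1$, $4.2$, $6.3$ at $\psi=\frac{i\pi}{20}$ for $i=9,10,11,12$, and is linear between consecutive nodes.

\begin{lemma}\label{lem:Z}
If $-\frac\pi{10}\le\psi\le\frac{3\pi}5$, $|a|\le m$ and $b\in\R$, then $Z\ge(0.03-\vartheta(\psi))\,a^2$.
\end{lemma}

\begin{proof}
The matrix $\mathsf M=\left(\begin{smallmatrix}\mathsf P+\vartheta&\mathsf X\\ \mathsf X&\mathsf N\end{smallmatrix}\right)$ is affine in the pair $(a,a^2)$. This pair lies in the triangle with vertices $(m,m^2)$, $(-m,m^2)$ and $(0,-m^2)$. It therefore suffices to show $\mathsf M\ge0.03$ at these three vertices. Let $\lambda_+,\lambda_-,\lambda_0$ be the corresponding smallest eigenvalues. Evaluating \eqref{eq:PXN} at $\psi=\frac{i\pi}{20}$ and rounding down gives
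\[
\footnotesize\setlength{\arraycolsep}{3pt}
\begin{array}{c|ccccccccccccccc}
i&-2&-1&0&1&2&3&4&5&6&7&8&9&10&11&12\\\hline
\lambda_+&.41&.60&.68&.74&.86&1.10&1.47&1.94&2.44&2.92&3.27&3.03&2.20&1.46&.83\\
\lambda_-&2.30&3.13&3.44&3.25&2.75&2.20&1.81&1.65&1.65&1.58&1.12&.34&.34&.35&.40\\
\lambda_0&.98&1.32&1.41&1.36&1.29&1.35&1.65&2.19&2.90&3.56&3.66&2.77&2.08&1.33&.73
\end{array}
\]
Estimating \eqref{eq:PXN} frequency by frequency, we find $|\partial_\psi^2\mathsf P|\le61$, $|\partial_\psi^2\mathsf X|\le52$ and $|\partial_\psi^2\mathsf N|\le29$ at each vertex. Hence $\|\partial_\psi^2\mathsf M\|\le100$ between nodes. By \eqref{eq:interp}, $\mathsf M\ge0.34-\frac{100}8(\frac\pi{20})^2>0.03$.
\end{proof}

The defect will be absorbed by a Hardy inequality with the following weight.

\begin{lemma}\label{lem:j}
Let $P$ be admissible with radius $1$, and set $j(r):=r^{-9/5}\int_0^r\vartheta(\psi(y))\,y^{-1/5}dy$ on $\mathcal C_P$. Then $0\le j\le1.1$.
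\end{lemma}

\begin{proof}
Where $\psi\ge\frac{2\pi}5$ we have
\[
\log\frac1r\le X(\psi):=\int_\psi^{3\pi/5}\frac{d\psi'}{A_0(\psi')-m}.
\]
Both $X$ and the integrand are convex. The trapezoidal rule therefore shows that $X(\frac{i\pi}{20})$ is at most $0.563$, $0.388$, $0.242$, $0.115$, $0$ for $i=8,\dots,12$. Integrating by parts, and using Jensen's inequality on each cell, we get
\begin{align*}
j(1)&\le\int_{2\pi/5}^{3\pi/5}\vartheta'\cdot\tfrac54\big(1-e^{-4X/5}\big)\,d\psi\\
&\le0.35\cdot0.396+1.75\cdot0.279+2.1\cdot0.167+2.1\cdot0.057<1.1 .
\end{align*}
The function $\vartheta(\psi(r))$ is nondecreasing and vanishes for $r\le e^{-0.563}$. This gives $j\le0.46\,\vartheta/r$. Hence $D_+j=\vartheta/r-\frac95j\ge0$, and so $j\le j(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diss}]
By scaling, let $P$ have radius $1$. All integrals are over $\mathcal C_P$. Since $E$ vanishes on the axis, $\Lb\int E^2=\int\Lb(E^2)$. By \eqref{eq:E} we have $2r^2\Lb E=-\partial_aW$. Together with \eqref{eq:ab}, this yields
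\[
-D_-\cE(P)=\int E^2\,dr+\int rE\,\partial_aW\,\frac{dr}{r^3}+2pab\big|_P .
\]
Next, $D_+W=(rE-a)\partial_aW+qa\,\partial_bW+A\,\partial_\psi W$. This says that $rE\,\partial_aW=D_+W-2W+Z$. As $W=O(r^4)$, we obtain
\begin{equation}\label{eq:id}
-D_-\cE(P)=\int E^2\,dr+\int Z\,\frac{dr}{r^3}+(W+2pab)\big|_P .
\end{equation}

Put $k=3-j\in[1.9,3]$. Integrating $L(ka^2/r)$ gives
\[
\int E^2\,dr=ka^2\big|_P+\int\Big[(rE-ka)^2+(kj+D_+j)\,a^2\Big]\frac{dr}{r^2},
\]
and $kj+D_+j\ge\frac95j+D_+j=\vartheta/r$. We insert this into \eqref{eq:id} and apply Lemmas \ref{lem:range} and \ref{lem:Z}:
\begin{gather*}
-D_-\cE(P)\ge\int(rE-ka)^2\frac{dr}{r^2}+0.03\int a^2\frac{dr}{r^3}+Q,\\
Q:=\Big[(k+\chi)a^2+\big(4c(1+s)-\kappa a\big)ab+nb^2\Big]_P .
\end{gather*}
The two integrals control $\int E^2\,dr$, which is at least $\frac34\cE(P)$.

It remains to show $Q\ge12.9\,b_-^2$. At $P$ we have
\[
|c|\le0.3091,\qquad k+\chi\ge0.47,\qquad n\ge13.71+8|c|,\qquad \kappa>0 .
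\]
If $b>0$, then $Q\ge0$, because $|4c(1+s)-\kappa a|\le3.6$ and $3.6^2<4\cdot0.47\cdot13.71$. If $b\le0$, we drop the nonnegative term $-\kappa a^2b$ and minimize in $a$. This gives
\[
Q\ge\Big(13.71+8|c|-\frac{16c^2}{0.47}\Big)b^2\ge12.9\,b^2 .\qedhere
\]
\end{proof}

\subsection{Trapping}
The blowup time is not known in advance, and an ingoing ray need not remain admissible. We therefore follow a staircase of null segments which closes in on the backward cone of the singularity from outside. For $\frac\pi2\le\psi\le\frac{3\pi}5$ we have $B_0\le0$, and we set
\[
\Gamma(\psi):=51\int_{\pi/2}^\psi|B_0|=51\big(\psi-\tfrac\pi2+1-\kappa\big)\simeq\big(\psi-\tfrac\pi2\big)^2 .
\]
Since $\Gamma(\frac{3\pi}5)>2.758$, there is $\psi^*<\frac{3\pi}5$ with $\Gamma(\psi^*)=\frac{11}4$. We call a point \emph{trapped} if
\[
\tfrac\pi2<\psi\le\psi^*\qquad\text{and}\qquad\cE\le\Gamma(\psi).
\]
At admissible points $D_-\psi=|B_0|+b$, so Proposition \ref{prop:diss} gives
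\begin{equation}\label{eq:trap}
D_-\big(\Gamma(\psi)-\cE\big)\ge51|B_0|\big(|B_0|+b\big)+12.9\,b_-^2\ge\tfrac12B_0^2 .
\end{equation}

\begin{lemma}\label{lem:stair}
There is a universal $\omega\in(0,1)$ with the following property. If \eqref{eq:crit} holds, then $T\le2\rho_*$, and every outgoing ray with $0\le\tau<T$ contains an admissible point whose radius $\rho$ satisfies, with $\ell:=T-\tau$,
\begin{equation}\label{eq:stair}
2\rho\ge\ell,\qquad \Big(\frac{2\rho}\ell-1\Big)+\Big(\psi-\frac\pi2\Big)+\sqrt\cE\le C\ell^\omega .
\end{equation}
\end{lemma}

\begin{proof}
We construct a path of admissible points that alternately moves forward along ingoing rays and backward along outgoing rays. Along such a path $\tau$ is nondecreasing and $v$ is nonincreasing.

\emph{Step 1: The path cannot approach $\tau=T$ at a positive radius.} Suppose it does. Lemma \ref{lem:range} gives $|\psi|+|A|\le C\sqrt r$ in the region between the axis and the path. By \eqref{eq:Y}, $|\Lb Y|\le Cr^{-1/2}$ there. Followed backward, ingoing rays stay in this region until they meet $\tau=0$. Hence $Y$ is bounded. Integrating twice along outgoing rays shows that $u=\psi/r$ is bounded near $(T,0)$. This contradicts the maximality of $T$.

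\emph{Step 2: Reaching a trapped point.} By Lemma \ref{lem:basic}, $H(\psi)=h-a\ge h-\frac12\sqrt\cE$. Also $H\le H(\frac\pi2)$ on $(-\infty,\frac\pi2]$. So \eqref{eq:crit} implies $\psi>\frac\pi2$ at the initial point.

If $\psi\ge\psi^*$ there, we start the path at a point of the same outgoing segment where $\psi=\psi^*$. By Lemma \ref{lem:basic}, this point is trapped.

Otherwise we follow the ingoing ray. As long as $\frac\pi2\le\psi\le\psi^*$, the functional $\cE$ does not increase and $D_-h=-\sin2\psi\ge0$. Thus $h-\frac12\sqrt\cE$ is nondecreasing. It follows that $\psi-\frac\pi2$, and with it $D_-h$, stays above a positive constant. But $h$ is bounded at admissible points. Hence $\psi$ reaches $\psi^*$ at a positive radius, and that point is trapped.

\emph{Step 3: Iteration.} Let $P_i$ be trapped, with radius $\rho_i$, and put $M_i=\Gamma(\psi(P_i))$. By Lemma \ref{lem:range}, $|D_-\psi|\lesssim(\psi-\frac\pi2)+\sqrt\cE$ at admissible points. So there is a universal $\delta>0$ such that $\psi<\frac{3\pi}5$ on the ingoing ray from $P_i$ down to the radius $e^{-\delta}\rho_i$.

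By \eqref{eq:trap}, $\Gamma(\psi)>\cE$ on this segment after $P_i$. In particular $\psi>\frac\pi2$, and the whole segment is admissible. By Gronwall's inequality, $\psi-\frac\pi2\lesssim\sqrt{M_i}$ on it. At its endpoint $P_i'$, Proposition \ref{prop:diss} gives
\[
\cE(P_i')\le M_{i+1}:=\min\big\{\Gamma(\psi(P_i')),\ e^{-c_0\delta}M_i\big\},\qquad M_{i+1}>0 .
\]
Let $P_{i+1}\in\mathcal C_{P_i'}$ be the point with $\psi>\frac\pi2$ and $\Gamma(\psi)=M_{i+1}$. It is trapped, by Lemma \ref{lem:basic}. Between $P_{i+1}$ and $P_i'$ we have $D_+\psi\ge2-m$. Therefore
\[
e^{-\delta-C\sqrt{M_i}}\le\rho_{i+1}/\rho_i\le e^{-\delta},\qquad 0\le v(P_i)-v(P_{i+1})\lesssim\rho_i\sqrt{M_i}.
\]

\emph{Step 4: Conclusion.} The sequences $\tau(P_i)$ and $v(P_i)$ are monotone and have a common limit $T^*\le2\rho_*$. Step 1 gives $T\ge T^*$. On the other hand, $P_i\to(T^*,0)$ and $\psi(P_i)>\frac\pi2$, so $T=T^*$.

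On the $i$-th ingoing segment we have $\ell\simeq\rho_i$ and $0\le2\rho-\ell=v(P_i)-T\lesssim\rho_i\sqrt{M_i}$. Finally, $M_i$ decays at least at a universal geometric rate, and $\rho_i$ at most at a universal geometric rate. So $\sqrt{M_i}\le C\rho_i^\omega$ for a universal $\omega\in(0,1)$. This proves \eqref{eq:stair}, after enlarging $C$ to cover the compact segment from Step 2.
\end{proof}

\subsection{Convergence to the profile}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $T$ and $\ell$ be as in Lemma \ref{lem:stair}. We write $[F]$ for the difference between the values of a quantity $F$ on $\psi$ and on $\psi_T$. Constants may depend on the solution. We must show $|[\psi]|\lesssim r\ell^{\omega-1}$ for $r<\ell$ and $\tau\ge0$.

\emph{Inside the backward cone, $r\le\ell/2$.} At $r=\ell/2$ we have $\psi_T=\frac\pi2$. By \eqref{eq:stair} and the boundedness of $A$, it follows that $|[\psi]|\lesssim\ell^\omega$ there. Moreover, $D_+[\psi]=[A_0]+a$, where $A_0'\ge0.64$ in the relevant range and $|a|\lesssim\ell^\omega\sqrt{r/\ell}$. Integrating inward, and using $[h]=[H]+a$, we get
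\[
|[\psi]|+|[h]|\lesssim\ell^\omega\sqrt{r/\ell}.
\]
The function $N(\psi)+4s^2A$ vanishes to third order at $(\psi,A)=0$. So \eqref{eq:Y} yields
\[
|\Lb[Y]|\lesssim\ell^{\omega-3/2}r^{-1/2}.
\]
Going backward along an ingoing ray, $\ell$ increases twice as fast as $r$. Integrating back to $\tau=0$ gives $|[Y]|\lesssim\ell^{\omega-1}$. Two integrations along the outgoing ray then give $|[\psi]|\lesssim r\ell^{\omega-1}$.

\emph{Outside the cone, $\ell/2\le r<\ell$.} Fix $\tau'<T$. For $x\in[\frac12,1)$, let $G(x)$ be the supremum of $\ell^{-\omega}(|[\psi]|+|[h]|)$ over the compact set $\{0\le\tau\le\tau',\ \frac12\le r/\ell\le x\}$. Backward ingoing rays stay in this set until they meet $\tau=0$. The first equation in \eqref{eq:Y} therefore gives
\[
|L[h]|\lesssim1+G(r/\ell)\,\ell^{\omega-1}.
\]
We integrate this inequality, and $L(r[\psi])=[h]$, outward from $r=\ell/2$. The result is $G(x)\le C+C\int_{1/2}^xG$, with $C$ independent of $\tau'$. Gronwall's inequality completes the proof.
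\end{proof}

\section{Collapse of the exponential map}\label{sec:exp}

\noindent The second ingredient concerns one particular solution.

\begin{theorem}\label{thm:exp}
The solution of \eqref{eq:u} with data $(u,\partial_tu)=(1,0)$, that is, $(\psi,\partial_t\psi)=(r,0)$, satisfies \eqref{eq:crit} with $\rho_*=1.04$.
\end{theorem}

We only need this solution in the triangle $\mathcal T=\{0\le t\le r,\ t+r\le2.08\}$. There we compare it with its Taylor polynomial in time,
\[
\tp=r+\zeta,\qquad\zeta=t^2f+t^4g,\qquad f=\frac{2r-\sin2r}{2r^2},\qquad g=\frac{\sin2r}{6r^2}\big(1-\sinc^2r\big).
\]
Since $f'=2r^{-3}\cos r\,(\sin r-r\cos r)$, the function $f$ increases on $[0,\frac\pi2]$, and $f\le\frac2\pi$ on $\mathcal T$. Taylor expansion gives $f\le\frac23\sin r$ on $[0,1.4]$, and $|g|\le\frac1{18}|\sin2r|$.

\subsection{The residual}
Let $\mathcal R=r(\partial_t^2-\partial_r^2)(r\tp)+\sin2\tp$. Using $12r^2g=r(rf)''-2f\cos2r$, we find
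\[
\mathcal R=\sin(2r+2\zeta)-\sin2r-2\zeta\cos2r+t^4K_1,\qquad K_1(r):=2g\cos2r-r(rg)'' .
\]

\begin{lemma}\label{lem:res}
On $\mathcal T$ we have $|\partial_t\mathcal R|\le1.92\,t^3$ and $|\mathcal R|\le0.48\,t^4$.
\end{lemma}

\begin{proof}
Differentiating gives $\partial_t\mathcal R=4t^3(K_1-K_2)$, where
\[
K_2=\Lambda\sin(2r+\zeta),\qquad\Lambda=(2f+4t^2g)(f+t^2g)\sinc\zeta\ge0 .
\]
We show that $|K_1-K_2|\le0.48$.

The function $3rg=\sinc2r-\sinc2r\,\sinc^2r$ is the difference of the characteristic functions of two probability measures. Their second moments are $\frac43$ and $2$, and their fourth moments are $\frac{16}5$ and $\frac{48}5$. So the derivatives of $rg$ of orders $2,3,4$ are bounded by $\frac{10}9$, $2.18$, $\frac{64}{15}$. From $g(r)=\int_0^1(rg)'(\theta r)\,d\theta$ we get $|g'|\le\frac59$ and $|g''|\le0.73$. Hence $|K_1''|\le20$ on $[0,2.1]$. By \eqref{eq:interp}, $K_1$ is within $0.026$ of the linear interpolant of the following rounded values:
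\[
\footnotesize\setlength{\arraycolsep}{4pt}
\begin{array}{c|ccccccccccc}
r&0&.1&.2&.3&.4&.5&.6&.7&.8&.9&1.0\\
K_1&0&.000&.003&.011&.026&.049&.079&.115&.156&.196&.231\\\hline
r&1.1&1.2&1.3&1.4&1.5&1.6&1.7&1.8&1.9&2.0&2.1\\
K_1&.256&.264&.252&.214&.151&.064&-.044&-.166&-.292&-.413&-.519
\end{array}
\]

\emph{The range $r\le1.4$.} Here $\zeta\le0.7t^2$, so $2r+\zeta\le\pi$ and $K_2\ge0$. Thus $K_1-K_2\le0.3$. For the lower bound we first use
\[
K_2\le\big(2f+\tfrac29r^2\big)\big(f+\tfrac1{18}r^2\big),
\]
whose right side increases with $r$. For $r\le0.7$ it gives $K_2\le0.43$, while $K_1\ge-0.03$. For $0.7\le r\le0.8$ it gives $K_2\le0.55$, while $K_1\ge0.08$.

For $0.8\le r\le1.4$ we have $K_1\ge0.13$ and $f\ge0.469$. Hence
\[
\Lambda\le2f^2e^{3g\zeta/f^2}\le\tfrac89\sin^2r\;e^{0.758\zeta}.
\]
The angles $r$, $r$ and $\pi-2r-\zeta$ sum to $\pi-\zeta$. By the concavity of $\log\sin$,
\[
\sin^2r\,\sin(2r+\zeta)\le\sin^3\tfrac{\pi-\zeta}3\le\tfrac{3\sqrt3}8e^{-\zeta/\sqrt3-2\zeta^2/9}.
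\]
Thus $K_2\le3^{-1/2}e^{0.181\zeta-2\zeta^2/9}\le0.6$. In all three cases $K_1-K_2\ge-0.47$.

\emph{The range $r\ge1.4$.} Here $\Lambda\le0.85$ and $\zeta\le0.65(2.08-r)^2$. Therefore
\[
K_1-K_2\le K_1+0.85\max\big\{0,\ 2r+0.65(2.08-r)^2-\pi\big\}.
\]
The last term is convex, and the right side is at most $0.39$ at the nodes. So $K_1-K_2\le0.42$. For the lower bound, on $[1.4,1.6]$ we have $K_1\ge0$ and $K_2\le0.85\sin2.8<0.29$. On $[1.6,2]$ we have $K_1\ge-0.44$ and $K_2\le0$. On $[2,2.08]$ we have $K_1\ge-0.55$ and $K_2\le-0.4$.
\end{proof}

\subsection{The error on the outgoing cone}
Let $\tilde A$, $\tilde h$ and $\tilde a$ be computed from $\tp$. Define $\tilde E$ by inserting $\tp$ into the second formula in \eqref{eq:E}.

\begin{lemma}\label{lem:err}
For $t=r\le1.04$,
\[
|\psi-\tp|\le0.02\,r^4,\qquad|h-\tilde h|\le0.09\,r^4,\qquad|E-\tilde E|\le1.1\,r^3 .
\]
\end{lemma}

\begin{proof}
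Let $\eta=r(\psi-\tp)$. It is smooth on $\mathcal T$ and vanishes to sixth order at $t=0$. So $M:=\sup_{\mathcal T}r|\partial_t\eta|/t^5$ is finite, and $|\eta|\le Mt^6/(6r)$. We have
\[
\Lb L\eta=-\frac{\sin2\psi-\sin2\tp+\mathcal R}{r},
\]
and $t|\partial_t\tp|\le1.64$ on $\mathcal T$. Lemma \ref{lem:res} therefore gives
\begin{equation}\label{eq:src}
|\Lb L\eta|\le0.48\,\frac{t^4}r+\frac M3\frac{t^6}{r^3},\qquad|\Lb L\partial_t\eta|\le1.92\,\frac{t^3}r+3.1\,M\frac{t^5}{r^3}.
\end{equation}
Put $I_{k,l}=\int_0^1(1-y)^k(1+y)^{-l}dy$. Direct integration gives
\[
I_{3,1}\le0.212,\qquad I_{3,1}-I_{3,2}\le0.0297,\qquad I_{4,1}\le0.174,\qquad I_{6,3}\le I_{5,3}\le0.119 .
\]
For $t\le r$, d'Alembert's formula maps the sources $t^3/r$ and $t^5/r^3$ to
\[
\int_0^t(t-y)^3\operatorname{artanh}\frac yr\,dy\le\frac{I_{3,1}}4\frac{t^5}r
\qquad\text{and}\qquad
\int_0^t\frac{(t-y)^5\,ry}{(r^2-y^2)^2}\,dy\le(I_{3,1}-I_{3,2})\frac{t^5}r .
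\]
In both cases $r$ times the integral is largest at $r=t$, where equality holds. Hence $M\le1.92\cdot0.053+3.1\cdot0.0297\,M$, so $M\le0.113$. This proves the first estimate.

Integrating \eqref{eq:src} along the ingoing ray from $(0,2r)$ to $(r,r)$ gives
\begin{align*}
|h-\tilde h|=|L\eta|&\le\big(0.48\,I_{4,1}+\tfrac M3I_{6,3}\big)r^4\le0.09\,r^4,\\
|L\partial_t\eta|&\le\big(1.92\,I_{3,1}+3.1\,MI_{5,3}\big)r^3\le0.45\,r^3 .
\end{align*}
As a function of $(\psi,h)$, the expression $\sigma A+\kappa A_0$ has partial derivatives $\kappa(2\sigma-A)$ and $\sigma$. By the explicit bounds \eqref{eq:der} and \eqref{eq:corner} below, we have $0\le\psi\le1.72$ and $0\le A\le3$ on the segment joining $(\psi,h)$ to $(\tp,\tilde h)$. There $|\kappa(2\sigma-A)|\le2$. So \eqref{eq:E} yields
\[
|E-\tilde E|\le\big(2\cdot0.45+0.09\sqrt2+2\cdot0.02\big)r^3\le1.1\,r^3 .\qedhere
\]
\end{proof}

We record the values of the approximate solution on $t=r$, where primes now denote derivatives along this ray. With $\phi=(r^2-\sin^2r)\sin2r$,
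\begin{gather*}
\tp=2r-\tfrac12\sin2r+\tfrac16\phi,\qquad\tilde\Omega:=r\partial_t\tp=2r-\sin2r+\tfrac23\phi,\\
\tilde E=2\tilde\Omega'-\big(\kappa(\tp)\big)'-\frac{1+\kappa(\tp)-\sin2\tp}r .
\end{gather*}
On $[0,1.04]$, Leibniz' rule gives $|\phi'|\le1.39$, $|\phi''|\le5.7$ and $|\phi'''|\le23$. Hence
\begin{equation}\label{eq:der}
0.76\le\tp'\le2.72,\qquad|\tp''|\le3,\qquad|\tp'''|\le8,\qquad|\tilde\Omega'''|\le24 .
\end{equation}
At the endpoint $r=1.04$, rounded to four decimals,
\begin{equation}\label{eq:corner}
\tp=1.6926,\qquad\tilde A=2.7125,\qquad\tilde a=0.5984 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Applying \eqref{eq:der} to $e^{i\tp}$ and $e^{2i\tp}$ gives $|(\kappa(\tp))'''|\le53$ and $|(\sin2\tp)'''|\le203$. If $F(0)=0$, then $|(F/r)''|\le\frac13\sup|F'''|$. So $|\tilde E''|\le48+53+\frac{256}3<190$. By \eqref{eq:interp}, $\tilde E$ is within $0.04$ of the linear interpolant $E_*$ of the following rounded values:
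\[
\footnotesize\setlength{\arraycolsep}{4pt}
\begin{array}{c|ccccccccc}
r&0&.04&.08&.12&.16&.20&.24&.28&.32\\
\tilde E&0&-.051&-.083&-.099&-.098&-.083&-.054&-.012&.042\\\hline
r&.36&.40&.44&.48&.52&.56&.60&.64&.68\\
\tilde E&.106&.180&.261&.350&.444&.542&.643&.748&.856\\\hline
r&.72&.76&.80&.84&.88&.92&.96&1.00&1.04\\
\tilde E&.968&1.086&1.212&1.350&1.505&1.681&1.882&2.114&2.379
\end{array}
\]
Together with Lemma \ref{lem:err}, this gives
\[
\int_0^{1.04}\big(E-\tfrac54r\big)^2dr\le\int_0^{1.04}\Big(\big|E_*-\tfrac54r\big|+1.1\,r^3+0.04\Big)^2dr\le0.72 .
\]
For the last inequality, the integrand is convex on each cell. The integral is therefore at most its trapezoidal sum, which is $0.717$ to three decimals.

From now on all quantities are evaluated at $t=r=\rho_*=1.04$. Since $\int_0^{\rho_*}rE\,dr=\rho_*a$, expanding the square yields
\begin{equation}\label{eq:Ebound}
\cE\le0.72\,\rho_*+\tfrac52\rho_*^2\,a-\tfrac{25}{48}\rho_*^4+a^2\le a^2+2.704\,a+0.14 .
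\end{equation}
By Lemma \ref{lem:err} and \eqref{eq:corner} we have $1.669\le\psi\le1.717$, and $H'\le2$ in this range. So $|a-\tilde a|\le0.13\,\rho_*^4$, which gives
\[
0.445\le a\le0.752 .
\]
Thus $\cE\le2.74<\frac{11}4$. Moreover,
\[
h-\tfrac\pi2-2=a+H(\psi)-H(\tfrac\pi2)\ge a+0.19 .
\]
By \eqref{eq:Ebound}, $4(a+0.19)^2-\cE\ge3a^2-1.184\,a>0$. This is the second inequality in \eqref{eq:crit}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda=|\mu u_0(0)|$, and let $\pm$ be the sign of $\mu u_0(0)$. The function $u^\lambda(t,x)=\pm\lambda^{-1}u(t/\lambda,x/\lambda)$ solves \eqref{eq:u} with data
\[
\Big(\frac{u_0(x/\lambda)}{u_0(0)},\ \frac{u_1(x/\lambda)}{\lambda u_0(0)}\Big).
\]
As $\lambda\to\infty$, these data converge to $(1,0)$ in $C^\infty_{loc}(\R^5)$. By Section \ref{sec:local}, $u^\lambda$ converges in $C^2(\mathcal T)$ to the solution in Theorem \ref{thm:exp}. The values of $\cE$ and $h$ at $(1.04,1.04)$ are continuous in this topology. Hence $u^\lambda$ satisfies \eqref{eq:crit} for all large $\lambda$. We apply Theorem \ref{thm:crit} and undo the scaling.
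\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noise}]
As in \cite{DPD,GHL}, we write $u=w+z$, where $z$ solves the linear wave equation with forcing $\dot{\mathcal W}$ and zero data. Almost surely $(z,\partial_tz)\in C([0,\infty);H^7\times H^6)$. We fix such a path. Then $w$ solves \eqref{eq:u} with $N(rw+rz)$ in place of $N(ru)$, and Section \ref{sec:local} applies to this equation as well. Since $z$ is bounded on bounded time intervals, it suffices to prove \eqref{eq:conv} for $w$.

We rescale $w$ and $z$ as above and drop the index $\lambda$. The rescaled $(z,\partial_tz)$ tends to zero in $C([0,5];H^7_{loc}\times H^6_{loc})$. Hence, for $\psi:=rw$ and large $\lambda$, the inequalities \eqref{eq:crit} hold at $(1.04,1.04)$ with a margin independent of $\lambda$. Also $\varepsilon:=\|z\|_{C^1(\{t,r\le5\})}\to0$. It remains to check that the proof of Theorem \ref{thm:crit} tolerates the perturbation.

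With $F:=N(\psi+rz)-N(\psi)$, the equations become
\begin{gather*}
D_-h=-\sin2\psi+F,\qquad D_-a=-pb+F,\qquad D_+b=qa+F,\\
r^2\Lb E=\kappa Ab-\chi a+D_+F-pF .
\end{gather*}
The right sides in \eqref{eq:Y} acquire the terms $D_+F-F$ and $D_+F+F$, respectively. Since $N'=4\sin^2$,
\begin{equation}\label{eq:F}
|F|+|D_+F|\lesssim\varepsilon r\min\big\{(|\psi|+|A|+r)^2,\ 1+|A|\big\}.
\end{equation}

Lemmas \ref{lem:basic} and \ref{lem:j}, and the statements on $\psi$ and $A$ in Lemma \ref{lem:range}, do not use the equation. So if $P$ is admissible with radius $\rho\le1.04$, then on $\mathcal C_P$
\[
|F|+|D_+F|\lesssim\varepsilon\rho\,(r/\rho)^2,\qquad|b|\lesssim\big(\sqrt{\cE(P)}+\varepsilon\rho\big)\sqrt{r/\rho}.
\]
After rescaling $P$ to radius $1$, the additional terms in \eqref{eq:id} are
\[
-2\int E\,(D_+F-pF)\,\frac{dr}{r^2}-\int F\,\partial_bW\,\frac{dr}{r^3}-2aF\big|_P .
\]
Since $|\partial_bW|\lesssim\sqrt r$, their sum is at most $C_1\varepsilon\rho$ in absolute value. We take the constant $C_1$ so large that also $|F(P)|\le C_1\varepsilon\rho$, and we define
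\[
\hat\cE=\cE+2C_1\varepsilon r,\qquad\hat h=h-C_1\varepsilon r .
\]
Then $\hat\cE$ is nondecreasing along outgoing rays, and $H(\psi)\ge\hat h-\frac12\hat\cE^{1/2}$. At admissible points,
\[
D_-\hat\cE\le-c_0\hat\cE-12.9\,b_-^2,\qquad D_-\hat h\ge-\sin2\psi,\qquad|b|\lesssim\hat\cE^{1/2}.
\]
These are the properties of $(\cE,h)$ used in Steps 2--4 of Lemma \ref{lem:stair}. For large $\lambda$, the pair $(\hat\cE,\hat h)$ satisfies \eqref{eq:crit}. In Step 1 the new contribution to $\Lb Y$ is bounded. So Lemma \ref{lem:stair} remains valid.

Finally, consider the proof of Theorem \ref{thm:crit}. By \eqref{eq:F}, the new terms in \eqref{eq:Y} are $O(r^2/\ell)$ inside the cone and $O(\ell(1+|[A]|))$ outside it. Since $\omega<1$, they are dominated by the terms already estimated there. This proves \eqref{eq:conv} for all large $|\mu|$, for almost every path. The statement on probabilities follows by dominated convergence.
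\end{proof}

\end{document}
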